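\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Aff}{\mathbf A}
\newcommand{\h}{\mathfrak h}\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}
\newcommand{\cc}{\mathfrak c}\newcommand{\rs}{\mathrm{rs}}\newcommand{\HH}{\mathrm H}
\newcommand{\E}{\mathscr E}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Br}{Br}
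\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Ht}{ht}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\title{The average size of the 2-Selmer group of non-hyperelliptic curves of genus 3 with a marked point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Laga proved that the $2$-Selmer groups of Jacobians of plane quartics with a marked rational hyperflex have average size at most $3$. We drop the requirement that the marked point be special, and we obtain an equality. Over all pointed plane quartics $(C,P)$ such that $P$ is not a flex, ordered by height, the $2$-Selmer group has average size exactly $6$, and its quotient by the class of $K_C-4P$ has average size exactly $3$. The proof counts integral orbits on a cone over the symmetric variety of type $E_7/A_7$. Lattice point counting is replaced by equidistribution of adelic periods, and the cusp is cut off without any case analysis.
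\end{abstract}
\tableofcontents

\section{Introduction}

Most known averages of Selmer groups in large families of curves come from counting lattice points in a representation. The model is the theorem of Bhargava and Shankar on elliptic curves \cite{BS}, which Bhargava and Gross carried over to hyperelliptic curves \cite{BG}. In the non-hyperelliptic case, Laga \cite{La1} bounded the average size of the $2$-Selmer group by $3$ for plane quartics with a marked hyperflex. His later treatment of all the ADE families \cite{La2} gives the bound $6$ for plane quartics with a marked flex, and Oller \cite{Ol} allowed infinitely many congruence conditions in these bounds.

A quartic has at most $24$ flexes, so these results concern special pointed curves. For a general marked point, Thorne \cite{Th2} described $2$-descent by orbits on a symmetric variety that is not a vector space, and asked whether this has similar applications. We show that it does.

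\subsection{Statement of results}

Let $C/\Q$ be a smooth plane quartic and let $P\in C(\Q)$ be neither a flex nor a hyperflex. Move $P$ to $P_\infty=(0:1:0)$ and its tangent to the line at infinity, and eliminate the monomials $x^3y$, $xy^2$, $y^2$. Then $C$ becomes the projective closure $C_b$ of
\begin{equation}\label{eq:curve}
y^3+x^2y^2+(p_2x^2+p_3x+p_4)y=dx^4+q_3x^3+q_4x^2+q_5x+q_6 .
\end{equation}
The tuple $b=(d,p_2,\dots,q_6)\in\Q^8$ is unique up to the action of $\Q^\times$ in which $d$ has weight $2$ and $p_i,q_i$ have weight $i$. Put
\[\Ht(b)=\max\bigl(|d|^{1/2},|p_i|^{1/i},|q_i|^{1/i}\bigr).\]
Let $\E$ be the set of $b\in\Z^8$ with $C_b$ smooth. Let $\E_{\min}$ consist of those $b\in\E$ for which $\ell^{-1}\cdot b\notin\Z^8$ for every prime $\ell$. Every pair $(C,P)$ comes from an element of $\E_{\min}$, unique up to the action of $-1$.

Let $J_b$ be the Jacobian of $C_b$, and let $\kappa_b\in\Sel_2J_b$ be the class of $K_{C_b}-4P_\infty$. Put $\Sel_2^\natural J_b=\Sel_2J_b/\langle\kappa_b\rangle$. Throughout, $\mathcal F$ is either $\E_{\min}$ or a nonempty subset of $\E$ defined by finitely many congruence conditions.

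\begin{theorem}\label{thm:main}
We have
\[
\lim_{X\to\infty}\frac{\sum_{b\in\mathcal F,\ \Ht(b)<X}\#\Sel_2J_b}{\#\{b\in\mathcal F\mid \Ht(b)<X\}}=6,
\qquad
\lim_{X\to\infty}\frac{\sum_{b\in\mathcal F,\ \Ht(b)<X}\#\Sel^\natural_2J_b}{\#\{b\in\mathcal F\mid \Ht(b)<X\}}=3 .
\]
\end{theorem}

A point $P$ is a hyperflex exactly when $K_C-4P$ is trivial, and then $\Sel_2^\natural=\Sel_2$. The second formula is therefore the main theorem of \cite{La1} with a general point in place of a hyperflex, and with an equality in place of an upper bound. It agrees with the heuristics of Poonen and Rains \cite{PR}. Together with Laga's theorems, it leaves no restriction on the marked point:
\begin{center}
\begin{tabular}{c|c|c|c}
Contact of the tangent at $P$ & Number of moduli & Average of $\#\Sel_2$ & Reference\\\hline
$4$ & $5$ & $\le3$ & \cite{La1}\\
$3$ & $6$ & $\le6$ & \cite{La2}\\
$2$ & $7$ & $=6$ & Theorem \ref{thm:main}
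\end{tabular}
\end{center}
Each row is ordered by its own height, and the first two are only quoted here. The last row is open and dense in the moduli space of pointed curves of genus $3$.

\begin{corollary}\label{cor:rank}
The average rank of $J_b(\Q)$ for $b\in\mathcal F$ is at most $5/2$. The rank is $1$ or $2$ for a set of $b$ of lower density at least $1/3$. Among the $b\in\E$ for which \eqref{eq:curve} is smooth modulo $7$, at least one third satisfy $\#C_b(\Q)\le27$.
\end{corollary}

\subsection{Methods}

We use a $71$-dimensional cone $V$ with an action of $G=\SL_8/\mu_4$ whose invariants are the coefficients of \eqref{eq:curve}. It is a homogenized form of the variety in \cite{Th2}. There are four steps.

(1) Selmer elements give integral orbits. The base point comes from Steinberg's cross-section \cite{St}. We then follow the strategy of \cite{RT,La1,La2}: construct a torsor over a smooth total space and extend it by purity. We use a Hilbert scheme where Laga uses a compactified Jacobian.

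(2) Each level set of $d$ is homogeneous under $E_7$, so away from the cusp its points can be counted by the theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV}. Shankar, Siad and Swaminathan \cite{SSS} earlier combined Bhargava's averaging with homogeneous dynamics on a different symmetric variety.

(3) In the cusp we count separately on each orbit of a Borel subgroup of $E_7$, weighting a point by the height of the conormal space. This saves a power unless a certain dimension equality holds. We show geometrically that the equality forces the class to be $0$ or $\kappa_b$. The latter argument was suggested by the monodromy computations of \cite{GVX}.

(4) The lower bound needs a uniformity estimate. As in \cite{BS,Bh}, we trade divisibility of the discriminant by $p^2$ for a condition of codimension two modulo $p$. We do so by Poitou--Tate duality, after a reduction to $\SL_2$ like those in \cite{La1,Ol}. We then prove a form of Ekedahl's sieve for $V$; see \cite{CH} for the case of quadrics. This step gives no rate of convergence.

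\subsection{Organization}

In \S\ref{s:setup} we construct $V$ and relate it to the curves. Rational orbits are treated in \S\ref{s:orbits} and integral orbits in \S\ref{s:integral}. The counting is done in \S\ref{s:count}. Theorem \ref{thm:main} is proved in \S\ref{s:proof} and Corollary \ref{cor:rank} in \S\ref{s:points}.

\subsection{Notation and conventions}

We write $\A$ for the adeles of $\Q$ and $\Aff^n$ for affine space. Gothic letters denote Lie algebras, and $\perp$ refers to the Killing form of $\h$. Adelic groups carry their Tamagawa measures. Statements about orbits of algebraic groups are geometric unless a field is named.

\section{Setup}\label{s:setup}

\subsection{Definition of the variety}

Let $H$ be the pinned split simply connected group of type $E_7$ over $\Z$. It has maximal torus $T$, opposite maximal unipotent subgroups $U^\pm$, Weyl group $W$ and centre $Z_H\simeq\mu_2$. Number the simple roots $\alpha_i$, the fundamental weights $\varpi_i$ and the fundamental representations $\rho_i$ as Bourbaki does. Put $m_i=2\langle\varpi_i,\varpi_7^\vee\rangle$, so that
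\[(m_1,\dots,m_7)=(2,3,4,6,5,4,3),\qquad \textstyle\sum m_i=27.\]

On $H^+=(\Gm\times H)/\mu_2$ define $d(z,h)=z^2$ and $\rho_i(z,h)=z^{m_i}\rho_i(h)$. These embed $H^+$ in $\mathbb E=\Aff^1\times\prod\End(\rho_i)$, as a closed subset of $\{d\ne0\}$. A bar denotes closure in $\mathbb E$, and $\Gm$ scales $\mathbb E$ with weights $2,m_1,\dots,m_7$. A maximal torus $A\subset H$ gives a maximal torus $A^+\subset H^+$. The cocharacter $\mu(z^2)=(z,(2\varpi_7^\vee)(z)^{-1})$ of $T^+$ acts on the weight $\varpi_i-\sum k_j\alpha_j$ of $\rho_i$ by $d^{k_7}$. So $\mu(d)\in\overline{T^+}$ is defined for $d=0$ too.

Let $h\mapsto h^*$ be the anti-involution of $H^+$ that fixes $T^+$ and acts on each simple root $\SL_2$ by
$\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\mapsto\left(\begin{smallmatrix}a&-c\\-b&e\end{smallmatrix}\right)$.
Let $H^+$ act by $h\cdot x=hxh^*$. We define $V\subset\mathbb E$ to be the closure of the orbit of $1$. The action of $H$ on $V$ factors through the adjoint group $H^{\rm ad}$.

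If $d(x)\neq0$, the stabilizer $H_x$ is the fixed group of $\theta_x(h)=x(h^*)^{-1}x^{-1}$, which is a Chevalley involution. Thus $H_x$ is a form of $\SL_8/\mu_2$, it acts irreducibly on $\h/\h_x$, and $\dim V=71$. Let $V^\circ\subset V$ be the open set where every $\rho_i(x)$ is nonzero. Let $t_i(x)$ be the diagonal entry of $\rho_i(x)$ at the highest weight.

\begin{lemma}\label{lem:chart}
\begin{enumerate}
\item The map $(u,d,t)\mapsto u\mu(d)tu^*$ identifies $U^-\times\Aff^1\times T$ with the open set $\{t_1\cdots t_7\ne0\}$ of $V$. We call this set the chart.
\item We have $V=H\cdot\overline{T^+}$. Every $H$-orbit in $V^\circ$, or in the closure of its image in $\prod\mathbb P(\End\rho_i)$, meets $\{t_1\cdots t_7\neq0\}$.
\item The map $d\colon V^\circ\to\Aff^1$ is smooth. Its fibres $V_d$ are homogeneous under $H$ and have finitely many orbits under a Borel subgroup. The form $du\wedge dt_1\wedge\dots\wedge dt_7$ extends to an $H$-invariant relative volume form $\omega$ of weight $27$.
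\end{enumerate}
\end{lemma}
\begin{proof}
Let $v_i$ be a highest weight vector. For $x=u\mu(d)tu^*$ we have $\rho_i(x)v_i=\varpi_i(t)\rho_i(u)v_i$. Since $u\mapsto(\rho_i(u)v_i)_i$ is a closed immersion, the map in (1) is a closed immersion between varieties of dimension $71$.

The Cartan decomposition gives $V_1(\C)=K\cdot T(\C)$, where $K$ is the compact form. Using $W$, we see that every point with $d\ne0$ has a $K$-translate with $|t_i(x)|=\|\rho_i(x)\|$ for all $i$. Taking limits gives (2).

Each fibre of the chart is one orbit of $U^-T$. So $V_d$ is homogeneous and spherical, and has finitely many Borel orbits. The invariant volume form of $V_1$ is a multiple of $du\wedge dt_1\wedge\dots\wedge dt_7$, because both are invariant under $U^-T$. Scaling and density give the invariance for every $d$.
\end{proof}

\subsection{A family of curves}

Let $B=\Aff^8$ be the space of coefficients of \eqref{eq:curve}, and let $B_d$ be the slice with given $d$. We use the theorem of Kumar and Shioda \cite{KS} on the multiplicative family of type $E_7$. After completing the square and rescaling, it says that $B_1\simeq T/W$ over $\Q$, in such a way that the $28$ bitangents of the curve attached to $t\in T$ have slopes $(\chi(t)+\chi(t)^{-1})/2$. Here $\pm\chi$ runs over the $56$ weights of $\rho_7$.

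Let $M=T[2]/Z_H$. This is a symplectic space of dimension $6$ over $\F_2$, and $W$ surjects onto $\Sp(M)$. The reflection in $\alpha$ acts as the transvection along $\delta_\alpha=\alpha^\vee(-1)$. Put $a_i=\tr\rho_i$.

\begin{proposition}
There are identifications of graded rings $\Q[B]=\Q[d,a_1,\dots,a_7]=\Q[\overline{T^+}]^W$. At the generic point of $B$, the group $J[2]$ is the twist of $M$ by the $W$-cover $\overline{T^+}\to B$.
\end{proposition}
\begin{proof}
The $a_i$ restrict on $\mu(0)T$ to the characters of the Levi subgroup of type $E_6$ with highest weights $\varpi_i$. These are algebraically independent. Since $\Q[T^+]^W=\Q[d^{\pm1},a_i]$, the second equality follows.

Homogenizing the theorem above identifies $B\setminus B_0$ with $T^+/W$, the slopes being $\sqrt d\,(\chi(t)+\chi(t)^{-1})/2$. The description of $J[2]$ is then the classical one in terms of bitangents \cite[IX]{DO}.

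It remains to show that no $a_j$ has a pole along $B_0$. Indeed, $\Q[d,a_i]$ is then a subring of $\Q[B]$ with the same Hilbert series. Let $\nu=\sum c_i\varpi_i^\vee$ be the $d$-adic valuation of $t$, chosen dominant. The generic curve over $B_0$ is smooth, and only one of its bitangents passes through $P_\infty$. So $27$ of the slopes are integral, and $|\langle\chi,\nu\rangle|\le\frac12$ for all but at most one pair $\pm\chi$. Hence $\langle\varpi_7-\alpha_7,\nu\rangle\le\frac12$, which says that $c_7+\sum_{i\le6}m_ic_i\le1$.

The numbers $\langle\varpi_i,\varpi_i^\vee\rangle$ are $2,\frac72,6,12,\frac{15}2,4,\frac32$, so they are at most $m_i^2/2$. By Cauchy--Schwarz, $\langle\varpi_j,\varpi_i^\vee\rangle\le m_im_j/2$. Therefore $\langle\varpi_j,\nu\rangle\le m_j/2$, and $a_j$ is integral.
\end{proof}

\subsection{The discriminant polynomial}

For $\gamma\in\overline{H^+}$ define $\nabla_i(\gamma)\in\h$ by $(\nabla_i(\gamma),\xi)=\tr(\rho_i(\xi)\rho_i(\gamma))$. The Gram determinant $\Delta$ of $\nabla_1,\dots,\nabla_7$ is invariant under conjugation. So it lies in $\Q[B]$, and it has weight $54$.

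On $\mu(d)T$ it is, up to a constant, the square of $\det(\partial a_i/\partial\log t_j)$. Hence $d\nmid\Delta$, and $\Delta|_{B_1}$ is the Weyl discriminant \cite[\S8]{St}. It follows that $\Delta$ is geometrically irreducible. As $J[2]$ is ramified along $\Delta=0$, the polynomial $\Delta$ divides the discriminant of the quartic \eqref{eq:curve}. The latter has weight $6\cdot27-3\cdot36=54$, so the two agree up to a constant.

A superscript $\rs$ denotes the locus $\Delta\ne0$. Let $B^\flat$ be the union of $B^{\rs}$ and the set of smooth points of $\{\Delta=0\}$ with $d\ne0$. Its complement in $B$ has codimension at least $2$. The singular curves over $B^\flat$ are integral with a single node, which is not at infinity. We write $J^0=\operatorname{Pic}^0_{C/B^\flat}$. This is a smooth group scheme with connected fibres.

\subsection{The distinguished orbit}

The sets $I_1=\{1,4,6\}$ and $I_2=\{2,3,5,7\}$ each consist of mutually orthogonal simple roots. Let $s_i(c)=\left(\begin{smallmatrix}c&-1\\1&0\end{smallmatrix}\right)$ in the $i$th root $\SL_2$. Then $\mu(d)\prod_{I_1}s_i(c_i)$ and $\prod_{I_2}s_i(c_i)$ lie in the chart when all $c_i\ne0$, and so they always lie in $V^\circ$. Put
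\[
w=\prod_{i\in I_2}s_i(0),\qquad \theta=\theta_{w^{-1}},\qquad G=H^\theta/Z_H,\qquad \gamma_x=xw\quad(x\in V).
\]
Then $\gamma_{g\cdot x}=g\gamma_xg^{-1}$ for $g\in G$. If $d(x)\ne0$, then $\theta(\gamma_x)=\gamma_x^{-1}$ and $\theta_x\theta=\Ad\gamma_x$. We obtain a $G$-invariant map
\[\pi\colon V\to B,\qquad x\mapsto(d(x),a_1(\gamma_x),\dots,a_7(\gamma_x)).\]

\begin{lemma}
The map $\pi$ has a section $\sigma\colon B\to V^\circ$, and $G\simeq\SL_8/\mu_4$ is split.
\end{lemma}
\begin{proof}
Write $\prod_{I_2}s_i(c_i)=uwu^*$, where $u$ is the product of the elements $\left(\begin{smallmatrix}1&c_i/2\\0&1\end{smallmatrix}\right)$. Put $x=u^*\mu(d)\prod_{I_1}s_i(c_i)\,u$. Then $\gamma_x$ is conjugate to $\mu(d)\prod_{I_1}s_i(c_i)\prod_{I_2}s_i(c_i)$.

As in \cite[\S7]{St}, the diagonal block of this product at a weight $\chi$ vanishes unless $\chi$ is dominant. In that case it is a constant matrix times $\prod c_i^{\langle\chi,\alpha_i^\vee\rangle}$ times a nonnegative power of $d$. So $a_j-c_j$ is a polynomial in $d$ and those $c_i$ for which $\varpi_i$ has smaller height than $\varpi_j$. Thus $(d,c)\mapsto\pi(x)$ is an isomorphism, and this gives $\sigma$.

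For $d=1$ the product is Steinberg's cross-section, so for one rational $c$ the element $\gamma_x$ is regular unipotent. Its logarithm is a rational regular nilpotent element of $\g^\perp$. By \cite[Corollary 2.15]{Th1} (see also \cite[Proposition 1.9]{Th2}), this forces $G$ to be split.
\end{proof}

\subsection{Stabilizers}\label{ss:stab}

We use the following standard facts \cite{Ri}. The maximal tori $A\subset H$ inverted by $\theta$ are all $G$-conjugate, and $N_G(A)$ surjects onto the Weyl group. If $d(x)\neq0$, the semisimple part of $\gamma_x$ lies in some such $A^+$.

\begin{proposition}\label{prop:rs}
Let $x\in V^{\rs}$ and $b=\pi(x)$. The $\nabla_i(\gamma_x)$ span the Lie algebra $\cc_x$ of a maximal torus $A_x$ inverted by $\theta$, and $\gamma_x\in\overline{A_x^+}$. The fibre $\pi^{-1}(b)$ is a single $G$-orbit, with stabilizer $A_x[2]/Z_H\simeq J_b[2]$. Moreover $\g^\perp\cap\h_x^\perp=\cc_x$.
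\end{proposition}
\begin{proof}
Let $A$ be inverted by $\theta$. The set $G\cdot A^+w^{-1}\subset V$ has dimension $63+8$, so it is dense. On it the $\nabla_i(\gamma_x)$ commute and lie in $\g^\perp\cap\h_x^\perp$. Hence they commute and lie in $\g^\perp$ on all of $V$, and they lie in $\h_x^\perp$ on $V^\circ$.

If $\Delta(b)\neq0$, their span is abelian of dimension $7$ and the Killing form is nondegenerate on it. It therefore contains no nonzero nilpotent element. So the semisimple parts of its elements span a Cartan subalgebra, which it centralizes and therefore equals.

Points with $d\ne0$ are dense in each fibre of the equivariant map $x\mapsto A_x$, and they satisfy $\gamma_x\in A_x^+$. So the fibre over $A$ is $(\overline{A^+})^{\rs}w^{-1}$. The Weyl group acts freely on $(\overline{A^+})^{\rs}$, since an element fixing $\gamma$ fixes every $\nabla_i(\gamma)$. The quotient is $B^{\rs}$. This gives the statements on orbits and stabilizers. In particular $V^{\rs}=G\cdot\sigma(B^{\rs})\subset V^\circ$. Finally $\g\cap\h_x=0$, so $\g^\perp\cap\h_x^\perp$ has dimension $7$.
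\end{proof}

No root is trivial on $A_x[2]$. Consequently
\begin{equation}\label{eq:irr}
J_b[2]\text{ centralizes no nontrivial torus of }G.
\end{equation}

Now let $\pi(x)$ be a nodal point of $B^\flat$. Exactly one pair of roots $\pm\alpha$ is trivial on the semisimple part of $\gamma_x$. Its centralizer $L\subset H$ is $\theta$-stable. The derived group of $L$ is $\SL_2$, on which $\theta$ is nontrivial. The centre of $L$ is a torus of dimension $6$ inverted by $\theta$.

Let $db'$ be the standard volume form in the seven coordinates of $B$ other than $d$.

\begin{proposition}\label{prop:flat}
\begin{enumerate}
\item The map $G\times B\to V^\circ$, $(g,b)\mapsto g\cdot\sigma(b)$, is \'etale. It pulls $\omega$ back to $\omega_G\wedge db'$ for an invariant volume form $\omega_G$ on $G$.
\item The stabilizer of $\sigma|_{B^\flat}$ is $J^0[2]$.
\item Let $V^\flat$ be the image of $G\times B^\flat$. Then $Z=V\setminus V^\flat$ has codimension at least $2$.
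\end{enumerate}
\end{proposition}
\begin{proof}
(1) The pullback is $c(b)\,\omega_G\wedge db'$ for a nonzero polynomial $c$. On $B^{\rs}$ the function $c$ does not depend on the section. It is therefore homogeneous of weight $27-27=0$, hence constant.

(2) Work over the strict henselization at the generic point of $\Delta=0$. A section $\epsilon$ of $J^0[2]$ is fixed by inertia, so $\alpha(\epsilon)=1$. Two eigenvalues of $\rho_7(\gamma_\sigma)$ are congruent only if their weights differ by a multiple of $\alpha$. So a lift of $\epsilon$ to $H$ acts in $\rho_7$ as a signed sum of the idempotents given by Hensel's lemma, and it is integral. By normality the map $J[2]\to G$ extends to $J^0[2]$.

This is an open immersion into the stabilizer, since both groups are \'etale and separated. At a nodal point $J^0[2]$ has order $2^5$, and the stabilizer embeds in the invariants of a transvection, which also have order $2^5$.

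(3) The group $W$ permutes transitively the components of $\{d=0\}$ in $\overline{T^+}$, because $B_0$ is irreducible. By Lemma \ref{lem:chart}(2), the divisor $\{d=0\}$ of $V$ is thus the closure of $V_0$. No $V_d$ is contained in $Z$. So a divisor contained in $Z$ would meet a general $V_d$ in a $G$-stable divisor.

Geometrically $\operatorname{Pic}V_d=0$, and $G$ has no characters. That divisor would therefore be the zero set of an invariant function, that is, the preimage of a hypersurface in $B_d$. But this preimage contains $\sigma(b)$ for some $b\in B^\flat$.
\end{proof}

\section{Orbit parametrization}\label{s:orbits}

\subsection{Embedding the Selmer group}\label{ss:embed}

Let $k/\Q$ be a field and $b\in B^{\rs}(k)$. Using $\sigma(b)$ as base point, the $G(k)$-orbits in $\pi^{-1}(b)(k)$ correspond to the kernel of $\HH^1(k,J_b[2])\to\HH^1(k,G)$. Since $\HH^1(k,\SL_8)$ is trivial, this kernel is the zero set of the composite
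\[q\colon\HH^1(k,J_b[2])\to\HH^1(k,G)\to\HH^2(k,\mu_4)\subset\Br k .\]
The commutator pairing of the preimage of $J_b[2]$ in $\SL_8$ is $W$-invariant, and it is nonzero by \eqref{eq:irr}. So it is the Weil pairing. Zarhin's formula \cite[Proposition 2.9]{PR} then gives
\begin{equation}\label{eq:quad}
q(c+c')-q(c)-q(c')=c\cup c'.
\end{equation}
We call a class, or a point of its orbit, \emph{soluble} if it comes from $J_b(k)$. We call it \emph{distinguished} if it is $0$ or $\kappa_b$.

Let $Y\to B$ be the relative Hilbert scheme of subschemes $D\subset C_b$ of length $3$. It is proper over $B$. Let $Y^\flat$ be the open set where $b\in B^\flat$ and $D$ avoids the node.

\begin{lemma}
The scheme $Y$ is smooth and irreducible. It contains $\Aff^{11}$ as an open subset, and $Y\setminus Y^\flat$ has codimension at least $2$.
\end{lemma}
\begin{proof}
Restoring the monomials $x^3y,xy^2,y^2$ replaces $Y$ by $Y\times\Aff^3$. The equation then varies by the span $\Pi$ of all quartic monomials other than $y^4,xy^3,y^3z,x^2y^2$. We must show that the resulting section of $\HH^0(\mathcal O_D(4))$ over $\operatorname{Hilb}^3(\mathbb P^2)\times\Pi$ vanishes transversally.

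For the part of $D$ supported at $P_\infty$ this holds by moving $D$, since the curve is smooth there. Let $D'$ be the rest of $D$, and choose $\ell\in\langle x,z\rangle$ invertible on $D'$. Quadrics surject onto $\mathcal O_{D'}$, and $\Pi$ contains $z\ell$ times every quadric. So the image of $\Pi$ contains $z\mathcal O_{D'}$. The quotient $\mathcal O_{D'}/z$ has length at most $2$ and is spanned by $x^4$ and $x^3y$. Thus $Y$ is smooth of dimension $11$.

Subschemes of length $j$ supported at a given point of the plane form a family of dimension $j-1$. So every fibre of $Y\to B$ has dimension $3$, and the $D$ meeting a given point form a family of dimension at most $2$. This gives the irreducibility and the codimension.

Finally take $D=\{f(x)=0,\ y=g(x)\}$, with $f$ a monic cubic and $\deg g\le2$. The condition $D\subset C_b$ determines $q_4,q_5,q_6$, so these pairs form an open $\Aff^{11}$.
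\end{proof}

Pull back $[2]\colon J^0\to J^0$ along $D\mapsto D-3P_\infty$, and push out by Proposition \ref{prop:flat}(2). This gives a $G$-torsor $\mathcal P\to Y^\flat$ with an equivariant map $\mathcal P\to V$ over $B$.

\begin{theorem}\label{thm:embed}
Soluble classes satisfy $q=0$. Hence $\Sel_2J_b$ embeds in $G(\Q)\backslash\pi^{-1}(b)(\Q)$ for $b\in B^{\rs}(\Q)$.
\end{theorem}
\begin{proof}
By purity, $\Br Y^\flat=\Br Y\subset\Br\Aff^{11}=\Br\Q$. So the Brauer class of $\mathcal P$ is constant. It vanishes at $D=3P_\infty$, so it is zero. By Riemann--Roch, every point of $J_b(k)$ has the form $D-3P_\infty$. The second assertion follows from the Hasse principle for $\Br\Q$.
\end{proof}

\subsection{Recognizing distinguished orbits}

\begin{lemma}\label{lem:generic}
If $d\in\Q$ is not a square, then $\HH^1(B_d^{\rs},J[2])=\{0,\kappa\}$.
\end{lemma}
\begin{proof}
Since $M^W=0$, the group injects into the Galois invariants of its geometric counterpart. The fundamental group of $T^{\rs}(\C)/W$ is the Artin group of affine type $E_7$ \cite{Ng}. Its generators $\sigma_0,\dots,\sigma_7$ are conjugate, and they act by the transvections along the images $\delta_i$ of the affine simple roots.

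Let $c$ be a cocycle. For $j\ge2$, the relation $\sigma_0\sigma_j=\sigma_j\sigma_0$ gives
$\langle c(\sigma_0),\delta_j\rangle\delta_j=\langle c(\sigma_j),\delta_0\rangle\delta_0$.
So $c(\sigma_0)$ is orthogonal to $\delta_2,\dots,\delta_7$, which span the orthogonal complement of $\delta_0$. Thus $c(\sigma_0)\in(\sigma_0-1)M$. By conjugacy $c(\sigma_i)\in\F_2\delta_i$ for all $i$. There are at most $2^8$ cocycles and there are $2^6$ coboundaries, so the geometric group has order at most $4$.

The line at infinity meets $C_b$ in $2P_\infty+P_++P_-$, where $P_\pm=(1:\pm\sqrt d:0)$. The classes of $P_\pm-P_\infty$ have sum $\kappa$. This sum is geometrically nonzero, because $\Sp(M)$ fixes no theta characteristic. So these two classes are distinct, and Galois exchanges them. Only $0$ and $\kappa$ remain.
\end{proof}

\begin{proposition}\label{prop:dist}
Let $Q\subset H$ be the parabolic subgroup defined by a nontrivial cocharacter of $G$ over $\Q$, and let $\n$ be its nilradical. Let $x\in V^{\rs}(\Q)$. Then
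\[1+\theta\colon\n\cap\h_x^\perp\to\n\cap\g\]
is injective. If it is bijective and $d=d(x)$ is not a square, then $x$ is distinguished.
\end{proposition}
\begin{proof}
The kernel is $\n\cap\cc_x=0$. Suppose that the map is bijective, and put $P=Q\cap H^\theta$. The orbit $Q\cdot x$ has conormal space $\n\cap\h_x^\perp$ in $V_d$, so its codimension is $\dim H^\theta/P$. Let $\widetilde O$ be a $Q$-equivariant resolution of its closure. Then
\[f\colon\mathcal H=H^\theta\times^P\widetilde O\to V_d\]
is a proper $G$-map between smooth irreducible varieties of the same dimension.

Consider a covector at $x'\in V_d$ that kills the image of $df$ at some point above $x'$. We call such a covector critical. It lies in $\g^\perp\cap\h_{x'}^\perp$ and in a conjugate of $\n$, so it is nilpotent. Hence $f$ is finite \'etale over $V_d^{\rs}$.

We claim that $\mathcal T=\sigma^*\mathcal H$ is a $J[2]$-torsor over $B_d^{\rs}$. Granting this, $f^{-1}(x)$ is the twist of $\mathcal T_{\pi(x)}$ by the class of $x$, and it has a rational point. So $x$ has the class of $\mathcal T_{\pi(x)}$, and Lemma \ref{lem:generic} applies.

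To prove the claim, work over $\C$ with $d=1$. Let $B'\to B_1$ be the normalization of $B_1$ in $\mathcal T/J[2]$. It is irreducible, and $\pi f$ factors through it. We show that it is \'etale at every point $y$ above a nodal point $b\in B^\flat$.

Choose $x_0$ above $b$ with $\gamma_{x_0}$ semisimple, and let $L$ be as in \S\ref{ss:stab}. Then
\[\g^\perp\cap\h_{x_0}^\perp=\mathfrak l\cap\g^\perp=\mathfrak z(\mathfrak l)\oplus\C e_1\oplus\C e_2,\]
and the nilpotent elements of this space form the two lines $\C e_i$. Exponentiating a small ball in it gives a slice $\Sigma$ through $x_0$, transverse to the $G$-orbit. In coordinates $(c,u_1,u_2)\in\C^6\times\C^2$ on $\Sigma$, the map $\pi$ is $(c,u_1u_2)$. The preimage $f^{-1}(\Sigma)$ is a manifold. Approaching $y$ through regular semisimple points and using properness, we find a connected component $F$ of $f^{-1}(x_0)$ that maps to $y$.

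At each point of $F$ the critical covectors form a linear space of nilpotent elements. This space is $0$, $\C\,du_1$ or $\C\,du_2$. If $F$ is not a point, the first case never occurs, and the other two cases split $F$ into disjoint closed sets. So whether or not $F$ is a point, we may assume that $du_1$ is critical nowhere on $F$. Then $(c,u_1)$ is a submersion near $F$.

Small neighbourhoods of $F$ map onto neighbourhoods of $x_0$, because $f$ is proper and generically \'etale. So there is a point near $F$ above $(0,0,\varepsilon)$ with $\varepsilon\ne0$. It maps to $y$, and $(c,u_1u_2)$ is a submersion there. Thus $B'\to B_1$ has a local section through $y$. As $B'$ is normal, the map is \'etale at $y$.

By purity $B'$ is \'etale over $B_1=\Aff^7$, so $B'=B_1$. Thus $J[2]$ is transitive on the fibres of $\mathcal T$. The kernel of its action is stable under monodromy, so it is $0$ or $J[2]$. In the second case $J[2]$ would lie in a proper parabolic subgroup of $G$, and hence in a Levi factor. This contradicts \eqref{eq:irr}.
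\end{proof}

\section{Integral orbit representatives}\label{s:integral}

Give $V$ the integral structure induced by $\mathbb E$. Fix an even integer $N$ such that the Killing form is unimodular over $\Z[1/N]$, and such that the constructions of \S\ref{s:setup} and \S\ref{ss:embed} spread out over $\Z[1/N]$ with their stated geometric properties in every fibre.

\begin{theorem}\label{thm:integral}
\begin{enumerate}
\item Let $v$ be a place. For each compact subset of $B(\Q_v)$, there is a compact subset of $V(\Q_v)$ meeting every regular semisimple $G(\Q_v)$-orbit above it.
\item If $p\nmid N$, $b\in B(\Z_p)$ and $\Delta(b)\neq0$, then every soluble $G(\Q_p)$-orbit above $b$ meets $V(\Z_p)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The tori $A_x$ fall into finitely many $G(\Q_v)$-conjugacy classes, and each map $\overline{A_x^+}\to B$ is finite.

(2) The orbit comes from a point of $Y^\flat(\Q_p)$, which extends to $Y(\Z_p)$. Let $R$ be the regular local ring of $Y_{\Z_p}$ at the closed point of this section, with maximal ideal $\mathfrak m$. Let $\mathfrak p$ be the ideal of the section and $I$ the ideal of $Y\setminus Y^\flat$. Then $I\not\subset\mathfrak p$, and $I$ has height at least $2$.

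If $\dim R>2$, prime avoidance gives an element of $\mathfrak p\setminus\mathfrak m^2$ outside all primes of height $2$ containing $I$. Dividing by it preserves the properties just listed. We may thus assume that $\dim R=2$. The punctured spectrum then maps to $Y^\flat$.

Torsors under reductive groups extend across a closed point of a regular surface \cite[Th\'eor\`eme 6.13]{CTS}. So $\mathcal P$ extends over $R$, and so does its map to the affine scheme $V$. Restrict to $R/\mathfrak p=\Z_p$, where the torsor is trivial by Lang's theorem.
\end{proof}

\begin{proposition}\label{prop:node}
Let $p\nmid N$ and $b\in B^\flat(\Z_p)$, with $\Delta(b)\neq0$. Let $I_p\subset\HH^1(\Q_p,J_b[2])$ be the image of $\HH^1(\Z_p,J_b^0[2])$.
\begin{enumerate}
\item Every $x\in V^\flat(\Z_p)$ above $b$ is soluble, with class in $I_p$. The set $\{g\in G(\Q_p)\mid g\cdot x\in V^\flat(\Z_p)\}$ is a union of at most $2^{12}$ cosets of $G(\Z_p)$. It equals $G(\Z_p)$ if $p^2\nmid\Delta(b)$.
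\item If $p^3\mid\Delta(b)$, every class in $I_p$ is represented by a point of $V(\Z_p)$ that reduces into $Z$.
\item If $p^2\,\|\,\Delta(b)$, then $J_b[2]$ is unramified. There is a ramified class $t$ such that every class in $t+\HH^1_{\rm ur}$ is represented by a point of $V(\Z_p)$ that reduces into $Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The transporter from $\sigma(b)$ to $x$ is a $J_b^0[2]$-torsor over $\Z_p$. It comes from $J_b^0(\Z_p)$ by Lang's theorem. The number of cosets is at most $\#\HH^1(\Z_p,J_b^0[2])\cdot\#J_b[2](\Q_p)$.

If $p\,\|\,\Delta(b)$, inertia acts by a transvection. So whenever $p^2\nmid\Delta(b)$ we have $J_b^0[2](\Z_p^{\rm ur})=J_b[2](\Q_p^{\rm ur})$. Since $x$ and $g\cdot x$ are conjugate over $\Z_p^{\rm ur}$, it follows that $g$ is integral.

(2), (3) Take $x=\sigma(b)$. Here $d$ is a unit, so $\gamma_x\in H^+(\Z_p)$ has a topological Jordan decomposition. The centralizer $L$ of its part of order prime to $p$ is a reductive $\Z_p$-group of the shape described in \S\ref{ss:stab}. Write $\gamma_x=\gamma_0y$, where $\gamma_0$ centralizes $L$ and $y\in\SL_2(\Z_p)$ is topologically unipotent and inverted by $\theta$.

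The reduction of $x$ has finite stabilizer, so $y\not\equiv1\pmod p$. Hence the torus $\SL_2^\theta$ is split. We may take it to be diagonal, with
\[
y=\begin{pmatrix}a&u_1\\u_2&a\end{pmatrix},\qquad u_1\in\Z_p^\times,\qquad v_p(u_2)=v_p(a^2-1)=v_p(\Delta(b)).
\]
Put $x_j=\diag(p^{j/2},p^{-j/2})\cdot x$. This replaces $(u_1,u_2)$ by $(p^ju_1,p^{-j}u_2)$. For $0<j<v_p(\Delta(b))$ the point $x_j$ lies in $V(\Z_p)$. Its reduction is fixed by a torus, so it lies in $Z$. By Lang's theorem we can twist $x_j$ by any torsor under a finite \'etale subgroup of $G_{\Z_p}$ fixing it, and the twists have the same two properties.

In case (2) use $x_2$, whose class is $0$. It is fixed by the $2$-torsion of the centre of $L$, taken modulo $Z_H$. This group has order $2^5$ and also fixes $x$, so it is the finite part of $J_b^0[2]$.

In case (3) use $x_1$, and let $t$ be its class. Its off-diagonal entries have equal valuations, so $A_{x_1}$ extends to a torus of $L$ over $\Z_p$. Thus the whole stabilizer $J_b[2]$ extends to a finite \'etale subgroup of $G_{\Z_p}$. The class $t$ is ramified, since on inertia it takes the value $\delta_\alpha\neq0$.
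\end{proof}

\section{Counting}\label{s:count}

A real number $X\ge2$ acts on $V(\A)$ by scaling the real component. We write $\Phi_X(x)=\Phi(X^{-1}x)$. The letter $\Omega$ denotes a compact subset of $V(\A)$, on which implied constants may depend.

\subsection{Measures}

The form $\omega$ gives measures on the sets $V_d(\Q_v)$. Integrating over $d$ gives a measure on $V(\Q_v)$, of weight $29$. By Proposition \ref{prop:flat}(1),
\begin{equation}\label{eq:jac}
\int_{V(\Q_v)}\Phi=\int_{B(\Q_v)}\ \sum_{x\in G(\Q_v)\backslash\pi^{-1}(b)(\Q_v)}\frac1{\#J_b[2](\Q_v)}\int_{G(\Q_v)}\Phi(g\cdot x)\,dg\,db .
\end{equation}
Put $K_p=H(\Z_p)$, and let $K_\infty$ be a symmetric compact neighbourhood of $1$ in $H(\R)$. The next lemma is well known; compare \cite{Oe}.

\begin{lemma}\label{lem:degree}
Let $S\subset\Aff^n_{\Q_v}$ be a smooth locally closed subvariety of dimension $m$ and bounded degree. The induced volume of the part of $S(\Q_v)$ in the unit ball is $O(1)$, uniformly in $v$. If $v=p$, the points that reduce into a given variety of bounded degree and dimension less than $m$ have volume $O(1/p)$.
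\end{lemma}
\begin{proof}
Divide $S(\Q_v)$ according to which Pl\"ucker coordinate of the tangent space is largest. On each piece the corresponding projection to $\Aff^m$ has fibres of bounded size, and it changes volume locally by a bounded factor.
\end{proof}

\begin{lemma}\label{lem:vol}
A fixed compact subset of $V(\Q_v)$ meets each $V_d(\Q_v)$ in a set of volume $O(1)$. For $p\nmid N$ and $d\in\Z_p$, the set $V_d(\Q_p)\cap V(\Z_p)$ has volume $1+O(1/p)$, and its part outside $V^\circ(\Z_p)$ has volume $O(1/p)$. If $p\nmid Nd$, that part is empty and the volume is $1+O(1/p^2)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:chart}(2) and compactness, there is $c>0$ with the following property. For every $x\in V^\circ(\Q_v)$, a proportion at least $c$ of the $h\in K_v$ satisfy $|t_i(h\cdot x)|\ge c\|\rho_i(h\cdot x)\|$ for all $i$. For bounded $x$, such an $h\cdot x$ has bounded coordinates $u,t_i$ in the chart. Averaging over $h$ gives the first claim.

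For $p\nmid N$, a proportion $1-O(1/p)$ of the $h$ satisfy $|t_i(h\cdot x)|=\|\rho_i(h\cdot x)\|$ for all $i$. For integral $x$ the coordinates $u,t_i$ are then integral. So the volume is at most $1+O(1/p)$, while the $\Z_p$-points of the chart already have volume $(1-1/p)^7$. If $p\nmid Nd$, then $\#V_d(\F_p)=\#H(\F_p)/\#H_x(\F_p)$, and both groups are semisimple.
\end{proof}

\subsection{The main body}

We use two results. The first is \cite[Theorem 1.5]{EMMV}. Let $S$ be a simply connected semisimple $\Q$-group, and let $\iota\colon S\to H$ have finite kernel and image a maximal connected subgroup. Let $h\in H(\A)$ and $f\in C_c^\infty(H(\Q)\backslash H(\A))$. Then the mean of $f$ on $\iota(S(\Q)\backslash S(\A))h$ differs from $\int f$ by $O(\mathsf v^{-c}\mathcal S(f))$. Here $c>0$ is absolute and $\mathcal S$ is an adelic Sobolev norm. The number $\mathsf v^{-1}$ is the measure of the intersection of $h^{-1}\iota(S(\A))h$ with a fixed relatively compact neighbourhood of $1$, for the Haar measure giving the orbit mass $1$.

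The second is the weight formula of Borovoi and Rudnick \cite[\S\S3--4]{BR}. Let $d\in\Q^\times$ and fix $x_0\in V_d(\Q)$. A point of $V_d(\Q_v)$ has a class in $\HH^1(\Q_v,H_{x_0})$, and hence an invariant in $\HH^2(\Q_v,\mu_2)=\Z/2$. For $x\in V_d(\A)$ let $\epsilon(x)=\pm1$ according as the sum of these invariants is zero or not. Then the Tamagawa numbers $\tau(H_{x'})$, summed over the $H(\Q)$-orbits of rational points $x'\in H(\A)\cdot x$, add up to $1+\epsilon(x)$.

Let $D(d)$ be the product of the primes at which $d$ has odd valuation.

\begin{proposition}\label{prop:body}
There are $C,\eta_0>0$ with the following property. Let $\varphi\in C_c^\infty(H(\R))$ be nonnegative with integral $1$. Let $\Phi\ge0$ be an integrable function on $V_d(\A)$ that is invariant under the principal congruence subgroup $K(m)\subset H(\widehat\Z)$, and under $H^{\rm ad}(\Z_p)$ for all $p\nmid Nm$. If $D(d)>Nm$ and $g\in H^{\rm ad}(\R)$, then
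\[\sum_{x\in V_d(\Q)}(\varphi*\Phi)(g^{-1}\cdot x)=\Bigl(1+O_\varphi\bigl((m\|g\|)^CD(d)^{-\eta_0}\bigr)\Bigr)\int_{V_d(\A)}\Phi .\]
\end{proposition}
\begin{proof}
Put $\tilde\varphi=\varphi\otimes1_{K(m)}/\vol K(m)$ and $f(h)=\sum_{\gamma\in H(\Q)}\tilde\varphi(g^{-1}\gamma hg)$. Then $\int f=1$ and $\mathcal S(f)\ll(m\|g\|)^C$. The sum unfolds to
\[\sum_{x\in H(\Q)\backslash V_d(\Q)}\int_{H_x(\A)\backslash H(\A)}\Phi(g^{-1}h^{-1}\cdot x)\int_{H_x(\Q)\backslash H_x(\A)}f(sh)\,ds\,dh .\]
The inner integral is $\tau(H_x)$ times an average of means of the kind above, with $S$ the simply connected cover of $H_x$. Maximality holds because $\h/\h_x$ is irreducible.

The variety $V_d$ is the twist of $V_1$ by $\Q(\sqrt d)$, acting through multiplication by $Z_H$. This action comes from the nontrivial element of $N_H(H^\theta)/H^\theta$, which induces an outer automorphism because $H^\theta$ contains a maximal torus. So $H_x$ is an outer form that becomes inner over $\Q(\sqrt d)$.

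We claim that $\mathsf v\gg D(d)^{1/3}$. The kernel $\mu_2$ of $\iota$ satisfies the Hasse principle. So, up to a constant, $\mathsf v^{-1}$ is the Tamagawa measure of $\iota^{-1}(h\prod_vK_vh^{-1})$. Normalize the local measures by the Killing form of $\h$, as the product formula allows. Each local factor is $O(1)$ by Lemma \ref{lem:degree}.

Let $p\nmid N$ and $x'=h_p^{-1}\cdot x$. If the Killing form on $\h_{x'}\cap\h(\Z_p)$ is not unimodular, the factor is $O(p^{-1/2})$. If it is unimodular, then $\theta_{x'}$ preserves $\h(\Z_p)$, so $H_{x'}$ is reductive over $\Z_p$. In that case the factor is $1+O(p^{-2})$ and $p\nmid D(d)$. This proves the claim.

By the two quoted results, the sum is therefore $\int(1+\epsilon(x))\Phi(g^{-1}\cdot x)\,dx$, with the stated error. Choose $p\mid D(d)$ with $p\nmid Nm$. Let $k\in H^{\rm ad}(\Z_p)$ map to a nonsquare unit $u\in\HH^1(\Q_p,Z_H)$. The centre of $S$ is $\mu_4$ twisted by $\Q(\sqrt d)$, an extension of $Z_H$ by $\mu_2$. Its connecting map $\HH^1(\Q_p,Z_H)\to\HH^2(\Q_p,\mu_2)$ is cup product with $d$. So $\epsilon(k\cdot x)=(u,d)_p\,\epsilon(x)=-\epsilon(x)$, and the term with $\epsilon$ integrates to zero.
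\end{proof}

Call $d$ \emph{good} if $d\ne0$ and $D(d)>X$. Only $O(X^{3/2})$ of the $O(X^2)$ values of $d$ on $V(\Q)\cap X\Omega$ are not good. We write $\sum'$ for a sum over the $x\in V(\Q)$ with $d(x)$ good.

\begin{corollary}\label{cor:equi}
If $\Phi$ is bounded, compactly supported and almost everywhere continuous on $V(\A)$, then $X^{-29}\sum'\Phi_X(x)\to\int\Phi$. The points of a thin subset of $V(\Q)$ contribute $o(X^{29})$ to the sum.
\end{corollary}
\begin{proof}
By approximation and rescaling, we may assume that $\Phi=\prod\Phi_v$, where $\Phi_\infty$ is the convolution of some $\varphi$ with a continuous function, and each $\Phi_p$ is locally constant on $V(\Z_p)$ and zero outside it. Apply Proposition \ref{prop:body} for each good $d$. The functions $d\mapsto\int_{V_d(\Q_v)}\Phi_v$ are bounded, and they are continuous for $d\ne0$. For large $p$ they are $1+O(p^{-2})$ if $p\nmid d$ and $1+O(p^{-1})$ otherwise. So the mean of their product over the integers $d$ is the product of their means.

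A thin set misses a positive proportion of $V(\F_p)$ for infinitely many $p$ \cite[Theorem 3.6.2]{Se}. This gives the last assertion.
\end{proof}

The distinguished points form a thin set, since they lift to one of two irreducible covers of $V^{\rs}$ of degree $64$. The points with $J_b[2](\Q)\ne0$ or $\kappa_b=0$ also form a thin set. Indeed, $\Sp(M)$ fixes no nonzero vector and no theta characteristic.

\subsection{Cutting off the cusp}

Let $T_1\subset H^\theta$ be a split maximal torus. Let $\mathfrak a^+\subset\mathfrak t_1(\R)$ be the dominant cone for $G$, and let $2\rho_G$ be the sum of the positive roots of $G$. By reduction theory there is a compact set $\Omega_G\subset G(\A)$ with $G(\A)=G(\Q)e^{\mathfrak a^+}\Omega_G$. The part of $G(\Q)\backslash G(\A)$ coming from a unit box around $\lambda$ has measure $O(e^{-2\rho_G(\lambda)})$.

Let $Q_\lambda\subset H$ be the parabolic subgroup with roots $\alpha(\lambda)\ge0$, and let $\n_\lambda$ be its nilradical. Put $\|\xi\|_\lambda=\|\Ad(e^{-\lambda})\xi\|$. For a rational subspace $\mathfrak m\subset\h$, let $\covol_\lambda(\mathfrak m)$ be the covolume of $\mathfrak m\cap\h(\Z)$ in this norm. Finally put $S(\lambda,d)=V_d(\Q)\cap e^\lambda\cdot X\Omega$. The value $d=0$ is allowed.

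\begin{lemma}\label{lem:key}
For $|\lambda|\ll\log X$ we have, uniformly in $d$,
\[\sum_{x\in S(\lambda,d)}\covol_\lambda(\n_\lambda\cap\h_x^\perp)\ll_\varepsilon X^{27+\varepsilon}.\]
\end{lemma}
\begin{proof}
\emph{Reduction to a Borel orbit.} Choose a Borel subgroup $\mathcal B=T_1\mathcal N\subset Q_\lambda$. There are finitely many rational elements of the Levi subgroup of $Q_\lambda$ such that every $x\in V^\circ$ is moved by one of them into the open $\mathcal B$-orbit of $Q_\lambda\cdot x$. This follows from quasi-compactness for $V_0$ and $V_1$, and from scaling for the other $V_d$. These elements commute with $e^\lambda$.

So it suffices to treat one $\mathcal B$-orbit $O\subset V_d$ whose conormal space at $x$ is $\n_\lambda\cap\h_x^\perp$. Over $\overline\Q$ and up to scaling there are finitely many such orbits, which makes the constants below uniform. After rescaling and enlarging $\Omega$, we may assume that $\Omega=\Omega_\infty\times\prod V(\Z_p)$.

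\emph{Local measures.} Give $\h(\Q_p)$ the norm with unit ball $\h(\Z_p)$, and give $\h(\R)$ the norm $\|\cdot\|_\lambda$. These induce norms on $T_xV_d=\h/\h_x$ and on its subspace $T_xO$, and hence volumes on $V_d(\Q_v)$ and $O(\Q_v)$. Let $\mathsf m_v$ be $\|\omega\|_v$ times this volume on $O(\Q_v)$. We claim that for compact $E\subset V(\Q_v)$,
\begin{equation}\label{eq:kin}
\mathsf m_v(O\cap E)\ll\int_{V_d\cap K_v\cdot E}|\omega|_v ,
\end{equation}
uniformly in $v$, where for $v=\infty$ we first take $\lambda=0$.

Let $k(x,y)$ be the volume of $\{h\in K_v\mid h\cdot y=x\}$ for the right-invariant metric on $H$. Then $k(x,y)\asymp k(y,x)$, and $\|\omega\|(x)\asymp\|\omega\|(y)$ when $k(x,y)\neq0$. The coarea formula gives
\[\int_{V_d}k(y,x)\,dy=\vol K_v\gg1,\qquad\int_Ok(x,y)\,dx=\vol\{h\in K_v\mid h\cdot y\in O\}\ll1 .\]
The last bound is Lemma \ref{lem:degree}, applied to a translate of one of finitely many subvarieties of $H$. Integrating $\|\omega\|(y)k(x,y)$ over $x\in O\cap E$ and $y\in V_d$ in both orders gives \eqref{eq:kin}.

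By Lemma \ref{lem:vol}, and since $e^\lambda$ preserves $O$, we obtain
\begin{equation}\label{eq:mass}
\mathsf m_p(O\cap V(\Z_p))\ll1,\qquad \mathsf m_\infty(O\cap e^\lambda\cdot X\Omega_\infty)\ll X^{27}.
\end{equation}
Call $p$ ordinary if it lies outside a suitable fixed finite set and, when $d\neq0$, does not divide $d$. For ordinary $p$ the orbit $O$ has a smooth homogeneous model over $\Z_p$, and
\begin{equation}\label{eq:bdry}
\mathsf m_p\bigl((O\cap V(\Z_p))\setminus O(\Z_p)\bigr)\ll1/p .
\end{equation}
Inside $V^\circ(\Z_p)$ this is Lemma \ref{lem:degree}. Outside it, use \eqref{eq:kin} and Lemma \ref{lem:vol}.

\emph{Unfolding.} Let $\omega_O$ be a rational volume form on $O$ that is an eigenvector for $\mathcal B$, and write $\mathsf m_v=f_v|\omega_O|_v$. Then $f_v(x)$ is the norm of $\omega/\omega_O$, a generator of the determinant of the conormal space. So for rational $x$,
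\[\textstyle\prod_vf_v(x)\asymp\covol_\lambda(\n_\lambda\cap\h_x^\perp).\]
The points that we count have coordinates of size $X^{O(1)}$. They therefore lie in $O(\Z_p)$ for all $p>X^{C'}$, for a constant $C'$. Let $F_p$ be the restriction of $f_p$ to $O(\Z_p)$ for these $p$, and to $O\cap V(\Z_p)$ for the others. Let $F_\infty$ be the restriction of $f_\infty$ to $e^\lambda\cdot X\Omega_\infty$, and put $F=\prod F_v$.

Conjugation by $e^{-\lambda}$ keeps a compact subset of $\mathcal B(\R)$ bounded. So translating by such a subset, or by $\mathcal N(\widehat\Z)$, only changes $F$ by a bounded factor and enlarges $\Omega_\infty$ by a bounded amount. The quotient $O/\mathcal N$ is a torsor under a split torus $T_2$, a quotient of $T_1$. The fibres $O_t$ are homogeneous under $\mathcal N$. Averaging over $\mathcal N(\A)/\mathcal N(\Q)$ gives, with $\Omega_\infty$ enlarged on the right,
\[\sum_{x\in O(\Q)}F(x)\ll\sum_{t\in(O/\mathcal N)(\Q)}\prod_v\mathcal I_v(t),\qquad \mathcal I_v(t)=\int_{O_t(\Q_v)}F_v\,\Bigl|\frac{\omega_O}{d^\times t}\Bigr|_v .\]

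The integral of $\mathcal I_v$ over $t$ is bounded in \eqref{eq:mass}. Translating by a neighbourhood of $1$ in $T_1(\R)$ shows that $\mathcal I_\infty(t)\ll X^{27}$ for all $t$. The function $\mathcal I_p$ is invariant under a subgroup of bounded index in $T_2(\Z_p)$. So the sum of its suprema over the $T_2(\Z_p)$-cosets is $O(1)$.

For ordinary $p$, the set $O(\Z_p)$ contributes to $\mathcal I_p$ the indicator function of a single coset. By \eqref{eq:bdry} the sum of the suprema is then $1+O(1/p)$, and it is $1$ if $p>X^{C'}$. Each coset of $T_2(\widehat\Z)$ contains at most $2^7$ rational points. There are $O(\log X/\log\log X)$ primes that are not ordinary. The total is therefore
$\ll X^{27+\varepsilon}\prod_{p\le X^{C'}}(1+O(1/p))\ll X^{27+2\varepsilon}$.
\end{proof}

\begin{proposition}\label{prop:cusp}
Let $\lambda\in\mathfrak a^+$.
\begin{enumerate}
\item The set $S(\lambda,d)^{\rs}$ is empty unless $|\lambda|\ll\log X$.
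\item We have $\#S(\lambda,d)^{\rs}\ll X^{27+\varepsilon}e^{2\rho_G(\lambda)}$.
\item For each $\eta>0$ there is $\eta'>0$ with the following property. If $|\lambda|\ge\eta\log X$ and $d$ is not a square, then $S(\lambda,d)^{\rs}$ has $O(X^{27-\eta'}e^{2\rho_G(\lambda)})$ points that are not distinguished.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a large constant $K$, and suppose that $\lambda\ne0$. By the pigeonhole principle there is $R\asymp_K|\lambda|$, with $R\le|\lambda|/K$, such that no root of $H$ satisfies $R<|\alpha(\lambda)|<2KR$. Let $\lambda_0$ be the orthogonal projection of $\lambda$ to the common kernel of the roots with $|\alpha(\lambda)|\le R$. Then $|\lambda-\lambda_0|\ll R$, with a constant independent of $K$. So $\lambda_0$ is nonzero and dominant for $G$, and each root has $\alpha(\lambda_0)=0$ or $|\alpha(\lambda_0)|\ge KR$.

(1) The vectors $\nabla_i(\gamma_x)$ have bounded denominators, and $\|\nabla_i(\gamma_x)\|_\lambda\ll X^6$. If $|\lambda|/\log X$ is large, their components along the roots with $\alpha(\lambda_0)<0$ must vanish. Then $\cc_x$ normalizes $\n_{\lambda_0}$. This is impossible, since $\theta$ preserves $\n_{\lambda_0}$ and negates every root of $\cc_x$.

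(2) Let $\mathfrak m\subset\n_\lambda\cap\g$ be the image of the injection in Proposition \ref{prop:dist}. The map $1+\theta$ preserves $\h(\Z)$ and is bounded for $\|\cdot\|_\lambda$. Hence
\[\covol_\lambda(\n_\lambda\cap\h_x^\perp)\gg\covol_\lambda(\mathfrak m).\]
Consider one nonzero Pl\"ucker coordinate of $\mathfrak m\cap\h(\Z)$ in a basis of root vectors. It shows that the right side is $\gg\prod e^{-\alpha(\lambda)}$, where the product is over some $\dim\mathfrak m$ roots of $\n_\lambda\cap\g$. This is at least $e^{-2\rho_G(\lambda)}$. Now apply Lemma \ref{lem:key}, which also covers $\lambda=0$.

(3) Run the same argument with $\lambda_0$ in place of $\lambda$ and $Xe^{O(R)}$ in place of $X$. If $x$ is not distinguished, Proposition \ref{prop:dist} shows that the product omits a root. We gain a factor $e^{KR}$. The number of points is thus $\ll X^{27+\varepsilon}e^{2\rho_G(\lambda)+O(R)-KR}$. Take $K$ large and then $\varepsilon$ small.
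\end{proof}

\subsection{Counting integral orbits}

For a measurable function $\Psi\ge0$ on $V(\A)$ put
\[N(\Psi)=\sum_x\frac1{\#J_{\pi(x)}[2](\Q)}\int_{G(\A)}\Psi(g\cdot x)\,dg,\]
where $x$ runs over the $G(\Q)$-orbits in $V^{\rs}(\Q)$ that are not distinguished. The Tamagawa number of $G=\SL_8/\mu_4$ is $4$.

Fix $\eta>0$ so small that the error in Proposition \ref{prop:body} tends to $0$ for good $d$ whenever $m\ll X^{2\eta}$ and $g=e^\lambda$ with $|\lambda|\le\eta\log X$.

\begin{theorem}\label{thm:count}
For each $\varepsilon>0$ there is a relatively compact set $\mathcal G\subset G(\A)$, of measure between $4-\varepsilon$ and $4$, with the following property. For all large $X$ and all $0\le\Psi\le1_{X\Omega}$,
\[\Bigl|N(\Psi)-\int_{\mathcal G}{\sum}'\,\Psi(g^{-1}\cdot x)\,dg\Bigr|\le\varepsilon X^{29}.\]
In particular $N(\Phi_X)=(4\int\Phi+o(1))X^{29}$ for $\Phi\ge0$ as in Corollary \ref{cor:equi}, and the orbits contained in a thin set contribute $o(X^{29})$.
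\end{theorem}
\begin{proof}
The number $N(\Psi)$ is the integral over $G(\Q)\backslash G(\A)$ of the sum of $\Psi(g^{-1}\cdot x)$ over the regular semisimple $x$ that are not distinguished. Write $g\in e^\lambda\Omega_G$, and apply the results above to $\Omega_G\cdot\Omega$.

The values of $d$ that are not good contribute $O(X^{28.5+o(1)})$, by Proposition \ref{prop:cusp}(1) and (2). For good $d$, the range $|\lambda|\ge\eta\log X$ contributes $o(X^{29})$, by parts (1) and (3). For $|\lambda|\le\eta\log X$ the sum over good $d$ is $O(X^{29})$, by Proposition \ref{prop:body} and Lemma \ref{lem:vol}. So the range $R\le|\lambda|\le\eta\log X$ contributes at most $\varepsilon X^{29}/2$ once the constant $R$ is large.

Let $\mathcal G$ be a fundamental domain for the part with $|\lambda|\le R$. On it we may restore the distinguished points and those with $\Delta=0$, since they form a thin set. The last assertions follow from Corollary \ref{cor:equi} and dominated convergence.
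\end{proof}

\subsection{Counting with congruence conditions}

For $p\nmid N$ let $\mathcal W_p$ be the set of $x\in V(\Z_p)$ that reduce into $Z$ or satisfy $p^2\mid\Delta(\pi(x))$.

\begin{proposition}\label{prop:sieve}
Consider the points of $V(\Q)\cap X\Omega$ with $d$ good.
\begin{enumerate}
\item For large $n$, the number that lie in $\mathcal W_p$ for some prime $n<p\le X^\eta$ is $O(X^{29}/n)$.
\item Let $Z'\subset V$ be closed of codimension at least $2$. The number that reduce into $Z'$ modulo some prime $p>X^\eta$ is $o(X^{29})$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The polynomial $\Delta$ is reduced, $\pi$ is smooth on $V^\flat$, and $Z$ has codimension at least $2$. Together with Lemma \ref{lem:vol}, this bounds the volume of $\mathcal W_p\cap V_d$ by a function of $d$ modulo $p^2$ with mean $O(p^{-2})$. Apply Proposition \ref{prop:body} with level $O(p^2)$. The remaining local volumes have product $\ll X^{27}\prod_{\ell\mid d}(1+O(1/\ell))$, and the last factor has bounded mean in every residue class modulo $p^2$. So $p$ contributes $O(X^{29}/p^2)$.

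(2) First let $Z'=V\setminus V^\circ$. Then $p\mid d$, so there are $O(1)$ primes to consider for each $d$. The condition at $p$ is invariant under $H^{\rm ad}(\Z_p)$ and has volume $O(1/p)$. So Proposition \ref{prop:body} applies with bounded level, and gives the result.

By induction on the dimension, we may now assume that $Z'$ is irreducible and meets $V^\circ$. It is not $H$-stable, since the orbits in $V^\circ$ have codimension $1$. Put mass $X^{-29}$ at $X^{-1}x$ for each $x\in V(\Q)$ with $d$ good that reduces into $Z'$ modulo some $p>X^\eta$. By Corollary \ref{cor:equi}, any limit of these measures on $V(\A)$ has a density $f$ with $0\le f\le1$. We must show that $f=0$.

Let $\gamma_1,\dots,\gamma_k\in H(\Q)$ be such that the $\gamma_j^{-1}Z'$ are distinct. As $H$ acts linearly, they all have the same Hilbert function. Comparing it with that of $V$, we find an integral polynomial $\mathcal R$ of degree $O(\sqrt k)$ that vanishes on all of them but not on $V$.

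On a compact set, discard the points with $\mathcal R(x)=0$. By induction, also discard those that reduce into two of the $\gamma_j^{-1}Z'$ modulo the same large prime. For large $X$, only $O(\sqrt k)$ primes $p>X^\eta$ can divide $\mathcal R(x)$. Therefore
\begin{equation}\label{eq:sqrt}
\textstyle\sum_jf(\gamma_j\cdot x)\ll\sqrt k\quad\text{almost everywhere},
\end{equation}
with a constant depending only on $Z'$ and $\eta$.

Suppose that $E=\{f>\varepsilon\}$ has positive measure. By Fubini's theorem, $A_x=\{h\in H(\A)\mid h\cdot x\in E\}$ has positive measure for a set of $x$ of positive measure. For almost every $x$ there is a prime $\ell$ at which $H_{x_\ell}$ is unramified, so that $H_{x_\ell}(\Q_\ell)$ is not compact. The set $A_x$ is invariant on the right under this group. By strong approximation and the Howe--Moore theorem, the group acts ergodically on $H(\Q)\backslash H(\A)$.

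So for any two invariant sets $A',A''\subset H(\A)$ of positive measure, there is $\gamma\in H(\Q)$ such that $\gamma A'\cap A''$ has positive measure. By first confining the real components of $A'$ and $A''$ to small balls, we can make $\gamma$ avoid any given proper subvariety of $H$. Inductively we find $\gamma_1,\dots,\gamma_k$, with the $\gamma_j^{-1}Z'$ distinct, such that $\bigcap\gamma_j^{-1}A_x$ has positive measure. There are countably many tuples, so for one of them $\bigcap\gamma_j^{-1}E$ has positive measure. Then \eqref{eq:sqrt} gives $k\varepsilon\ll\sqrt k$, which is false for large $k$.
\end{proof}

\begin{proposition}\label{prop:weak}
Consider the pairs $(b,c)$ with $b\in\E$, $\Ht(b)<X$ and $c\in\Sel_2J_b\setminus\{0,\kappa_b\}$. Only $o(X^{29})$ of them admit a prime $p>X^\eta$ with $b\in B^\flat(\Z_p)$, $p^2\mid\Delta(b)$ and $c_p\in I_p$.
\end{proposition}
\begin{proof}
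To each $(b,p)$ we attach a class $c'\in\HH^1(\Q,J_b[2])$. If $p^3\mid\Delta(b)$, take $c'=0$. If $p^2\,\|\,\Delta(b)$, let $t$ be as in Proposition \ref{prop:node}(3). We claim that some $c'$ is soluble at every $v\ne p$ and lies in $t+\HH^1_{\rm ur}$ at $p$.

The local conditions ``soluble at $v\neq p$, unramified at $p$'' are self-dual. By Poitou--Tate duality, it suffices to show that $t\cup u_p=0$ for every global class $u$ satisfying them. We have $q(u_v)=0$ for $v\ne p$, so $q(u_p)=0$ by reciprocity. Also $q(t)=q(t+u_p)=0$, since both classes are represented by orbits. The claim now follows from \eqref{eq:quad}.

The class $c+c'$ is soluble away from $p$. By Proposition \ref{prop:node}, it is represented at $p$ by an integral point that reduces into $Z$. So $q(c+c')=0$, and $c+c'$ is a rational orbit. It is not distinguished: this is clear if $c'=0$, and otherwise $c+c'$ is ramified at $p$, whereas $\kappa_b$ comes from $J_b^0(\Z_p)$.

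Let $\Psi$ be the indicator function of the set of $x\in X\Omega$ such that $x_p$ reduces into $Z$ for some $p>X^\eta$. By Theorem \ref{thm:integral}, we can fix $\Omega$ so large that each orbit $c+c'$ contributes $\gg1$ to $N(\Psi)$. The map $(b,p,c)\mapsto(b,c+c')$ has fibres of bounded size, since only $O(1)$ primes $p>X^\eta$ divide $\Delta(b)$. Finally $N(\Psi)=o(X^{29})$, by Theorem \ref{thm:count} and Proposition \ref{prop:sieve}(2). Here we use that the elements of $\mathcal G$ are integral at all large primes.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Suppose first that $\mathcal F$ is defined by congruence conditions modulo $m$. Let $\mathcal F_p$ be its closure in $B(\Z_p)$, let $\mathcal F_\infty=\{\Ht<1\}$, and put $\mathsf c=\prod_v\vol\mathcal F_v$. The number of $b\in\mathcal F$ of height less than $X$ is $(\mathsf c+o(1))X^{29}$.

For $p\nmid Nm$ let $\varphi_p$ be the indicator function of $V(\Z_p)$. At the other places choose a continuous, compactly supported $\varphi_v\ge0$ whose integrals over the regular semisimple orbits above $\mathcal F_v$ are bounded below. Theorem \ref{thm:integral}(1) allows this.

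Let $n>Nm$ be large. For $v=\infty$ and for primes $v\le n$ put
\[\Phi_v(x)=\varphi_v(x)\Big/\int_{G(\Q_v)}\varphi_v(g\cdot x)\,dg\]
if $x$ is regular semisimple and soluble with $\pi(x)\in\mathcal F_v$. Put $\Phi_v(x)=0$ otherwise. For $p>n$ put $\Phi_p=\varphi_p/\vol G(\Z_p)$.

The function $\Phi=\prod\Phi_v$ is bounded and compactly supported, uniformly in $n$. It is continuous almost everywhere, because solubility is locally constant on $V^{\rs}(\Q_v)$. For the same reason, real solubility is preserved by positive scaling.

We have $\#(J_b(\Q_v)/2J_b(\Q_v))=|2|_v^{-3}\#J_b[2](\Q_v)$. So \eqref{eq:jac} gives $\int\Phi_v=|2|_v^{-3}\vol\mathcal F_v$ for $v=\infty$ and $v\le n$. For $p>n$, Lemma \ref{lem:vol} gives $\int\Phi_p=1+O(p^{-2})$. By Theorem \ref{thm:count},
\begin{equation}\label{eq:final}
N(\Phi_X)=\bigl(4\mathsf c+O(1/n)+o(1)\bigr)X^{29}.
\end{equation}
Let $s(X)$ be the number of pairs $(b,c)$ with $b\in\mathcal F$, $\Ht(b)<X$ and $c\in\Sel_2J_b\setminus\{0,\kappa_b\}$.

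\emph{Upper bound.} By Theorems \ref{thm:embed} and \ref{thm:integral}, each pair contributes at least $1/\#J_b[2](\Q)\ge2^{-6}$ to $N(\Phi_X)$. The pairs with $J_b[2](\Q)\ne0$ or $\kappa_b=0$ lie in a thin set, so there are $o(X^{29})$ of them. Hence $s(X)\le N(\Phi_X)+o(X^{29})$.

\emph{Lower bound.} Let $\Psi$ be the restriction of $\Phi_X$ to the points that avoid $\mathcal W_p$ for $n<p\le X^\eta$ and lie in $V^\flat(\Z_p)$ for $p>X^\eta$. Apply Theorem \ref{thm:count} and Proposition \ref{prop:sieve} to $\Phi_X-\Psi$. This gives
\[\lim_{n\to\infty}\limsup_{X\to\infty}X^{-29}N(\Phi_X-\Psi)=0 .\]
By Proposition \ref{prop:node}(1), every orbit contributing to $N(\Psi)$ is everywhere locally soluble, so it is one of our pairs. It contributes at most $1$, unless $p^2\mid\Delta(b)$ for some $p>X^\eta$. In that case it contributes $O(1)$, because there are $O(1)$ such primes. By Proposition \ref{prop:weak} there are $o(X^{29})$ orbits of this kind. Hence $s(X)\ge N(\Psi)-o(X^{29})$.

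Letting $n\to\infty$ in \eqref{eq:final}, we obtain $s(X)=(4\mathsf c+o(1))X^{29}$. By Hilbert's irreducibility theorem, $\kappa_b\ne0$ outside a set of density zero. So the average of $\#\Sel_2J_b$ is $2+4=6$. We saw above that the $b$ with $\kappa_b=0$ contribute $o(X^{29})$ Selmer elements. So the average of $\#\Sel_2^\natural J_b$ is $3$.

Finally, each $b\in\E$ is uniquely of the form $k\cdot b'$ with $k\ge1$ and $b'\in\E_{\min}$, and $C_b\simeq C_{b'}$ as pointed curves. By M\"obius inversion, passing from $\E$ to $\E_{\min}$ divides all the main terms by $\zeta(29)$. This completes the proof of Theorem \ref{thm:main}.\qed

\section{Applications to rational points}\label{s:points}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
The rank of $J_b(\Q)$ is at most $1+\dim\Sel_2^\natural J_b\le1+\frac12\#\Sel_2^\natural J_b$. This gives the bound $5/2$.

Since $\#\Sel^\natural_2J_b$ has average $3$, it is at least $4$ on a set of upper density at most $2/3$. Off this set the rank is at most $2$. Outside a set of density zero we have $\kappa_b\ne0$ and $J_b[2](\Q)=0$, and then the rank is positive.

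If the rank is at most $2$ and $C_b$ has good reduction at $7$, Coleman's bound \cite{Co} gives $\#C_b(\Q)\le\#C_b(\F_7)+4$. By the Weil bound this is at most $27$. It remains to apply the previous paragraph to the family defined by smoothness modulo $7$.
\end{proof}

\end{document}
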